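\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Fav}{Fav}
\newcommand{\R}{\mathbb R}
\newcommand{\He}{\mathbb H}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\hm}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Exact decay of projections]
{Exact decay of projections of unrectifiable self-similar sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the exact rate in the Besicovitch projection theorem for
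one-dimensional self-similar Cantor sets with equal ratios and no rotations,
including the four-corner Cantor set. On almost every line $V$, the projection
of the $\delta$-neighbourhood has length asymptotic to $c(V)/\log(1/\delta)$,
with an explicit constant $0<c(V)<\infty$. For most digit sets of large
cardinality the Favard length is asymptotic to $c/\log(1/\delta)$ as well. The
almost sure rate carries over to horizontal projections onto lines in the
Heisenberg groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $\A\subset\R^2$ be a set of $L$ points, not all on one line, and let $K$ be
the non-empty compact set with $K=\bigcup_{a\in\A}K_a$, where $K_a=a+L^{-1}K$.
If the sets $K_a$ are disjoint, we call $K$ the \emph{Cantor set with digits}
$\A$. Standard examples are the four-corner Cantor set and the one-dimensional
Sierpi\'nski gasket. Such a set has positive and finite length and is purely
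unrectifiable. The Besicovitch--Federer theorem, which Hovila \cite{H} extended
to isotropic projections and applied in Heisenberg groups, says that the
orthogonal projection $P_V(K)$ has length zero for almost every line $V$. Thus
$\hm^1(P_V(K(\delta)))\to0$, where $K(\delta)$ is the $\delta$-neighbourhood of
$K$. The theorem gives no rate, and the question of the rate is known as
Buffon's needle problem for $K$. We answer it for almost every line.

Let $\mu$ be the normalized length measure on $K$. Consider the measure
$|z-z'|^{-1}d\mu(z)\,d\mu(z')$ on $\bigcup_{a\ne b}K_a\times K_b$ and its image
on $G(2,1)$ under $(z,z')\mapsto(z-z')^\perp$. Let $\tau$ be the density of the
absolutely continuous part of this image with respect to the angle measure
$dV$, which has total mass $\pi$.

\begin{theorem}\label{main}
Let $K\subset\R^2$ be a Cantor set with $L$ digits. For almost every
$V\in G(2,1)$ we have $0<\tau(V)<\infty$ and
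\[
 \lim_{\delta\to0}\ \log(1/\delta)\,\hm^1\bigl(P_V(K(\delta))\bigr)
 =\frac{2\log L}{\tau(V)}.
\]
\end{theorem}

Earlier upper bounds concern the Favard length
$\Fav(E)=\int\hm^1(P_V(E))\,dV$. Write $\delta=L^{-k}$. Mattila \cite{M1} proved
that $\Fav(K(\delta))\ge c/k$, and Peres and Solomyak \cite{PS} gave the first
explicit upper bound. Nazarov, Peres and Volberg \cite{NPV} obtained
$O(k^{-p})$, $p<1/6$, for the four-corner set; see \cite{BLV,Ma} for further
power laws. For arbitrary digits Bond and Volberg \cite{BoV} obtained
$O(e^{-c\sqrt{\log k}})$. The order $1/k$ was established for random Cantor
sets, in expectation in \cite{PS}, and almost surely, with limits for grid
models, by Chang, Shmerkin and Suomala \cite{CSS}. As far as we know, it had not
been established for any of the sets $K$ above, either on average or on a
positive measure set of lines.

The reason behind Theorem \ref{main} is that, in almost every direction, the
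number of pieces of generation $k$ met by a line behaves like a critical
branching process. The theorem corresponds to Kolmogorov's estimate for the
survival probability of such a process, see \cite{AN}. There is no randomness
in $K$, so the independence has to come from transversality. The
Besicovitch--Federer theorem is used to show that the variance is not zero.

Section \ref{preli} contains notation and basic estimates, and Theorem
\ref{main} is proved in Section \ref{branch}. Section \ref{appl} has three
applications. The density of the smoothed projection of $\mu$ is asymptotically
exponentially distributed (Theorem \ref{yaglom}). For most digit sets with $L$
large, $\Fav(K(\delta))$ is asymptotic to $c/\log(1/\delta)$, so Mattila's bound
is attained by self-similar sets (Theorem \ref{favard}). The almost sure rate
also holds for projections onto lines in $\R^d$ and in $\He^n$ (Corollaries
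\ref{highdim} and \ref{heis}).

\section{Preliminaries}\label{preli}

We write $A\lesssim B$ or $A=O(B)$ if $|A|\le CB$, where $C$ depends only on $K$
and on fixed auxiliary functions. Lebesgue measure on $\R$ is denoted by
$|\cdot|$.

\subsection{Cantor sets and their projections}

After translating and scaling the digits we may assume that $0\in\A$ and
$K\subset B(0,1/100)$. For a word $w=(w_0,\dots,w_{k-1})\in\A^k$ put
\[
 z_w=\sum_{i<k}L^{-i}w_i,\qquad K_w=z_w+L^{-k}K,\qquad \mu_w=\mu|_{K_w}.
\]
Then $z_w\in K_w$ and $\mu(K_w)=L^{-k}$. If the longest common prefix of two
distinct words $w,w'\in\A^k$ has length $i$, then $|z-z'|$ is comparable to
$L^{-i}$ for all $z\in K_w$, $z'\in K_{w'}$. Hence $\mu(B(z,r))\lesssim r$, and
the mutual energies $I(w,w')=\iint|z-z'|^{-1}d\mu_w\,d\mu_{w'}$ satisfy
\begin{equation}\label{energy}
 \sum_{w\ne w'\in\A^k}I(w,w')\lesssim k.
\end{equation}
The growth bound also gives (see \cite{M2})
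\begin{equation}\label{L2}
 \int_{|\xi|\le R}|\hat\mu(\xi)|^2\,d\xi\lesssim R\qquad(R>0).
\end{equation}

Since the coordinates can be interchanged, it is enough to study the lines
$V_\theta$ spanned by $(\theta,1)$ with $|\theta|\le1$. We use the maps
$\pi_\theta(x,y)=\theta x+y$, defined for $\theta\in J=[-2,2]$. They are
transversal:
\begin{equation}\label{trans}
 |\{\theta\in J:|\pi_\theta z|\le r\}|\lesssim r/|z|.
\end{equation}

We need the following case of a theorem of Shmerkin
\cite[Theorem 6.2 and Lemma 1.7]{Sh}.

\begin{theorem}\label{shm}
Let $t_1,\dots,t_L\in\R$ and let $\nu$ be the law of
$\sum_{i\ge0}L^{-i}t_{\omega_i}$, where the $\omega_i$ are independent and
uniform on $\{1,\dots,L\}$. Suppose that for some $c>0$ and all large $k$ the
$L^k$ sums $\sum_{i<k}L^{-i}t_{\omega_i}$ are $c^k$-separated. Then for every
$\eps>0$ there is $C$ with $\nu([u-r,u+r])\le Cr^{1-\eps}$ for all $u\in\R$ and
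$0<r<1$.
\end{theorem}

By \eqref{trans}, the points $\pi_\theta z_w$, $w\in\A^k$, are
$L^{-4k}$-separated outside a set of $\theta$ of measure $O(L^{-k})$. So Theorem
\ref{shm} applies to $\pi_\theta\mu$ for almost every $\theta$.

The next lemma is a form of the classical Erd\H os--Kahane argument; compare
\cite{Ka}.

\begin{lemma}\label{sob}
There is $0<\gamma<1$ such that
$H(\theta)=\int_\R|\hat\mu(r\theta,r)|^4|r|^\gamma\,dr$ is integrable on $J$.
\end{lemma}

\begin{proof}
We have $\hat\mu(\xi)=\prod_{i\ge0}m(L^{-i}\xi)$, where
$m(\xi)=L^{-1}\sum_ae^{-2\pi ia\cdot\xi}$. Choose linearly independent
$a_1,a_2\in\A$. Since $0\in\A$, we have
$|m(\xi)|\le b(a_1\cdot\xi)b(a_2\cdot\xi)$ with
$b(t)=\exp(-c\dist(t,\mathbb Z)^2)$ and some $c>0$. Put
$S_q=\sup_t\sum_{r=0}^{L-1}b(t+r/L)^q$, so that $S_q\to1$ as $q\to\infty$.
Writing $t=t'+rL^{k-1}$ with $0\le t'<L^{k-1}$, we get by induction
\[
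 \int_0^{L^k}\prod_{i=1}^kb(L^{-i}t)^q\,dt\le S_q^k.
\]
Hence $\int_{|\xi|\le R}|\hat\mu|^q\lesssim R^{1/2}$ for some $q>4$ and all
$R\ge1$. By \eqref{L2} and H\"older's inequality,
$\int_{|\xi|\le R}|\hat\mu|^4\lesssim R^{1-2\gamma}$ for some $0<\gamma<1$.
Therefore
\begin{equation}\label{Hint}
 \int_JH\,d\theta\lesssim\int_{\R^2}|\hat\mu(\xi)|^4|\xi|^{\gamma-1}\,d\xi<\infty.
 \qedhere
\end{equation}
\end{proof}

From now on $\gamma$ is any number with the property in Lemma \ref{sob}.

\subsection{Smoothed projections}

For a function $\psi$ on $\R$ and $j\ge0$ put $\psi_j(u)=L^j\psi(L^ju)$ and
\[
 T_j\psi(\theta,u)=\int\psi_j(u-\pi_\theta z)\,d\mu(z).
\]
We often omit $\theta$. Convolutions, and integrals with no variable shown, are
taken in $u$. A superscript $w$ means that $\mu$ is replaced by $\mu_w$. For
$k\le j$ we have $T_j\psi=\sum_{w\in\A^k}T_j^w\psi$, and by self-similarity
\begin{equation}\label{ss}
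 T_j^w\psi(\theta,u)=T_{j-k}\psi\bigl(\theta,L^k(u-\pi_\theta z_w)\bigr).
\end{equation}

Fix a smooth even function $\phi$ with integral one which is positive on
$(-1,1)$ and zero elsewhere. Put
\[
 D_j=T_j\phi,\qquad F_j=T_j\mathbf 1_{[-4,4]},\qquad p_j=|\{u:D_j(u)>0\}|.
\]
Then $\int D_j=1$, and $p_j$ is the length of the $L^{-j}$-neighbourhood of
$\pi_\theta K$. Since $\pi_\theta K$ has diameter at most $1/20$,
\begin{equation}\label{count}
 \#\{w\in\A^k:\dist(u,\pi_\theta K_w)\le3L^{-k}\}\le F_k(u).
\end{equation}
By Fubini's theorem, \eqref{trans}, \eqref{energy} and \eqref{ss}, we have for
distinct $w,w'\in\A^k$
\begin{equation}\label{pairs}
 \int_J\int F_j^wF_j^{w'}\,du\,d\theta\lesssim I(w,w'),\qquad
 \int_J\int F_j^2\,du\,d\theta\lesssim j+1.
\end{equation}

For $0\le t\le1$ define
\[
 \alpha(u)=\int_{-\infty}^u(\phi_1-\phi),\qquad
 \beta^t=-\bigl((1-t)\phi+t\phi_1\bigr)',
\]
and $D_{j,t}=(1-t)D_j+tD_{j+1}$. The function $\alpha$ is odd and supported in
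$[-1,1]$. We have $D_{j+1}-D_j=T_j\alpha'=L^{-j}\partial_uT_j\alpha$ and
$L^{-j}\partial_uD_{j,t}=-T_j\beta^t$. Differentiating $\int G(D_{j,t})$ in $t$
and integrating by parts, we obtain for $G\in C^2([0,\infty))$ with $G(0)=0$
\begin{equation}\label{ito}
 \int G(D_{j+1})-\int G(D_j)
 =\int_0^1\!\!\int G''(D_{j,t})\,T_j\alpha\;T_j\beta^t\,du\,dt.
\end{equation}

We call a smooth function $\psi$ \emph{admissible} if it is supported in
$[-2,2]$, has integral zero, and satisfies $|\psi|,|\psi'|\le C_0$. Here $C_0$
is fixed so large that $\alpha$, $\alpha'$, $\beta^t$ and $\phi-\phi(\cdot+y)$,
$|y|\le1$, are admissible. For admissible $\psi$ we have
$|T_j^w\psi|\lesssim F_j^w$ and $|\hat\psi(r)|\lesssim\min\{|r|,|r|^{-1}\}$.
Plancherel's theorem and \eqref{L2}, applied on dyadic annuli, give
\begin{equation}\label{TL2}
 \int_J\int|T_j\psi|^2\,du\,d\theta\lesssim
 \int|\hat\mu(\xi)|^2\min\Bigl\{\frac{|\xi|}{L^j},\frac{L^j}{|\xi|}\Bigr\}^2
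 \frac{d\xi}{|\xi|}\lesssim1.
\end{equation}
All estimates below are uniform over admissible functions.

\section{Branching}\label{branch}

We regard $D_j(u)$ as the size of a population at time $j$. The first lemma says
that the fluctuations of two families are nearly uncorrelated once the families
have been apart for many generations.

\begin{lemma}\label{decor}
Let $\psi,\eta$ be admissible, let $w,w'\in\A^k$ be distinct, and let $l\ge0$
and $B\ge1$. Let $S$ be the set of $\theta\in J$ within distance $L^{-l}$ of
some $\theta_0\in J$ with $H(\theta_0)\le B$. Then
\[
 \int_S\Bigl|\int T^w_{k+l}\psi\;T^{w'}_{k+l}\eta\,du\Bigr|\,d\theta
 \lesssim B^{1/2}L^{-\gamma l/8}I(w,w').
\]
\end{lemma}

\begin{proof}
For bounded $l$ this follows from \eqref{pairs}, so let $l$ be large. Put
$r=\lfloor l/4\rfloor$ and $k'=k+l-r$. Since $I$ is additive, it suffices to
prove the estimate with $w,w'$ replaced by extensions $v,v'\in\A^{k'}$, the
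index $k+l$ being unchanged. By \eqref{ss} the inner integral is then
$L^{-k'}C_\theta(\pi_\theta Z)$, where
\[
 Z=L^{k'}(z_v-z_{v'}),\qquad
 C_\theta(s)=\int T_r\psi(\theta,u)\,T_r\eta(\theta,u+s)\,du.
\]
Here $|Z|\gtrsim L^{l-r}\ge L^{3r}$. The function $C_\theta$ is supported in
$[-5,5]$, and $|\partial_\theta C_\theta|\lesssim L^{2r}$. Moreover
\[
 |\hat C_\theta(t)|=|\hat\mu(t\theta,t)|^2\,|\hat\psi(L^{-r}t)\hat\eta(L^{-r}t)|
 \lesssim|\hat\mu(t\theta,t)|^2\,|L^{-r}t|^{\gamma/2},
\]
so $\|C_\theta\|_1\lesssim\|C_\theta\|_2\lesssim L^{-\gamma r/2}H(\theta)^{1/2}$.

Only the interval $J_Z=\{\theta\in J:|\pi_\theta Z|\le5\}$ contributes. It has
length $O(1/|Z|)$, and we may assume that it meets $S$. As $|Z|$ is large, the
slope of $\theta\mapsto\pi_\theta Z$ is then comparable to $|Z|$ in modulus.
There is $\theta_0$ with $H(\theta_0)\le B$ and
$|\theta-\theta_0|\lesssim L^{-3r}$ on $J_Z$. Replacing $C_\theta$ by
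$C_{\theta_0}$, we get
\[
 \int_{J_Z}|C_\theta(\pi_\theta Z)|\,d\theta
 \lesssim|Z|^{-1}\bigl(\|C_{\theta_0}\|_1+L^{-r}\bigr)
 \lesssim|Z|^{-1}B^{1/2}L^{-\gamma r/2}.
\]
Finally, $L^{-k'}|Z|^{-1}$ is comparable to $I(v,v')$.
\end{proof}

The variance produced in one generation is
$\kappa_j(\theta)=\int D_{j+1}^2-\int D_j^2$. By \eqref{ss} and \eqref{ito},
\begin{equation}\label{kappa}
 \kappa_j=\sum_{a\ne b}\int D^a_{j+1}D^b_{j+1}=2\int T_j\alpha\;T_j\beta^{1/2}.
\end{equation}
In particular $\kappa_j\ge0$. Using \eqref{ss} once more,
\[
 \kappa_{j+1}-\kappa_j=2\sum_{a\ne b}\int T^a_{j+1}\alpha\;T^b_{j+1}\beta^{1/2},
\]
so Lemma \ref{decor} gives
\begin{equation}\label{kconv}
 \int_{\{H\le B\}}|\kappa_{j+1}-\kappa_j|\,d\theta\lesssim B^{1/2}L^{-\gamma j/8}.
\end{equation}

\begin{lemma}\label{var}
For almost every $\theta$ the limit $\kappa(\theta)=\lim\kappa_j(\theta)$
exists, is positive and finite, and equals $\tau(V_\theta)/\sqrt{1+\theta^2}$.
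\end{lemma}

\begin{proof}
By \eqref{kconv}, for almost every $\theta$ the limit exists, is finite, and
$\sum_j|\kappa_j-\kappa|<\infty$. If $\kappa=0$ for such a $\theta$, then
$\int D_j^2$ is bounded. Then $\pi_\theta\mu$ has an $L^2$ density and
$|\pi_\theta K|>0$. By the Besicovitch--Federer theorem this happens only for a
null set of $\theta$.

To identify $\kappa$, write $z-z'=(x,y)$ and $\theta'=-y/x$. For large $j$,
\eqref{kappa} reads
\[
 \kappa_j(\theta)=\sum_{a\ne b}\iint(\phi*\phi)_{j+1}\bigl(x(\theta-\theta')\bigr)
 \,d\mu_a(z)\,d\mu_b(z'),
\]
and only pairs with $|x|$ comparable to $1$ contribute. For fixed $x$ the
integrand is $|x|^{-1}$ times an approximate identity in $\theta-\theta'$.
Divide the range of $|x|$ into finitely many short intervals, apply the
differentiation theorem for measures to each, and let the length of the
intervals tend to zero. This shows that $\kappa$ is almost everywhere the
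derivative of the distribution of $\theta'$ under
$\sum_{a\ne b}|x|^{-1}d\mu_a\,d\mu_b$. The formula follows from
$|z-z'|=|x|\sqrt{1+\theta'^2}$ and $d\theta=(1+\theta^2)\,dV$.
\end{proof}

Let $N$ be a large integer. For the rest of the paper we put
\[
 M=N^{1/1000},\qquad l=\lceil240\gamma^{-1}\log_LN\rceil,
\]
so that $L^{-l}\le L^{-\gamma l/8}\le N^{-30}$, and
\[
 \Theta_N=\{\theta\in[-1,1]:H(\theta)\le N^4\text{ and }
 \sup_uF_i(\theta,u)\le M\text{ for all }i\le6l\}.
\]
By Theorem \ref{shm} and Lemma \ref{sob}, almost every $\theta\in[-1,1]$ belongs
to $\Theta_N$ for all large $N$. Our key estimate concerns the functions
\[
 g_k(s)=\int\bigl(1-e^{-sD_k}\bigr)\,du,\qquad s\ge0.
\]

\begin{proposition}\label{key}
There is $\E_N:\Theta_N\to[0,\infty]$ with
$\int_{\Theta_N}\E_N\,d\theta\lesssim N^{-1/5}$ such that
\[
 \Bigl|g_k(s)-\frac{s}{1+\kappa_lks/2}\Bigr|\le\frac{\Lambda^4\E_N(\theta)}{N}
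\]
whenever $\theta\in\Theta_N$, $k\le N$, $\Lambda\ge1$ and $0\le s\le\Lambda/N$.
\end{proposition}

We first deduce Theorem \ref{main}. The proposition does not control the length
of the set where $D_k$ is positive but much smaller than $k$. For that set we
use self-similarity, in the spirit of \cite{PS,NPV}.

\begin{lemma}\label{rec}
There is a constant $C_1$ such that for all $k\ge0$, $k'\ge2$ and $h>0$,
\[
 p_{k+k'}\le|\{D_k>h\}|+p_{k'}\int_{\{D_{k+2}\le C_1h\}}D_{k+2}.
\]
The last integral is $O(h\,g_{k+2}(1/h))$.
\end{lemma}

\begin{proof}
The set $\{D_{k+k'}>0\}$ is the union of the sets $E_w=\{D^w_{k+k'}>0\}$,
$w\in\A^k$, and $|E_w|=L^{-k}p_{k'}$. Call $w$ light if $D_k(u)\le h$ for some
$u\in E_w$. The sets $E_w$ of the other words lie in $\{D_k>h\}$.

Let $w$ be light, with $u$ as above, and let $D^w_{k+2}(u')>0$. Since $L\ge3$,
we have $|u-u'|\le(\frac29+\frac1{20})L^{-k}$. So $\phi_{k+2}(u'-\cdot)$ is
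supported within $L^{-k}/2$ of $u$, whence $D_{k+2}(u')\le C_1D_k(u)\le C_1h$.
As $\int D^w_{k+2}=L^{-k}$, the proportion of light words is at most the
integral in the statement. The last claim holds because
$x\lesssim h(1-e^{-x/h})$ for $0\le x\le C_1h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For almost every $\theta$ we have $\E_N(\theta)\to0$ along the powers of two.
Fix such a $\theta$ for which Lemma \ref{var} holds. Apply Proposition \ref{key}
with the power of two $N\in[k,2k)$. Since $l\to\infty$ with $N$, we get
\begin{equation}\label{laplace}
 \lim_{k\to\infty}k\,g_k(t/k)=\frac{t}{1+\kappa t/2}\qquad\text{for every }t>0.
\end{equation}
As $p_k\ge g_k(t/k)$, letting $t\to\infty$ gives $\liminf kp_k\ge2/\kappa$.

Let $\eps>0$ be small. From $|\{D_k>\eps k\}|\le g_k(t/k)/(1-e^{-\eps t})$ we
obtain in the same way $\limsup k|\{D_k>\eps k\}|\le2/\kappa$. Lemma \ref{rec}
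with $h=\eps(k+2)$ and \eqref{laplace} now show that for all large $k$ and all
$k'\ge2$,
\[
 p_{k+k'}\le\frac{2/\kappa+\eps}{k}+\frac{C\eps}{\kappa}\,p_{k'},
\]
with $C$ independent of $\eps$. Write a large integer $r$ as $k+k'$ with
$k'=\lceil\sqrt\eps\,r\rceil$. Then
\[
 rp_r\le\frac{2/\kappa+\eps}{1-2\sqrt\eps}+\frac{C\sqrt\eps}{\kappa}\,k'p_{k'}.
\]
Taking one $\eps$ with $C\sqrt\eps/\kappa\le1/2$, we see by induction that
$rp_r$ is bounded. Taking upper limits and then letting $\eps\to0$, we conclude
that
\begin{equation}\label{kolm}
 \lim_{k\to\infty}kp_k=2/\kappa.
\end{equation}
With $c=\sqrt{1+\theta^2}$ we have $p_k=c\,\hm^1(P_{V_\theta}(K(L^{-k}/c)))$ and
$c\kappa=\tau(V_\theta)$. The theorem follows by monotonicity in $\delta$.
\end{proof}

It remains to prove Proposition \ref{key}. As in the diffusion approximation of
branching processes, two facts are needed: the local variance is proportional
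to the population (Lemma \ref{local}), and large jumps are negligible (Lemma
\ref{lind}). Put
\[
 \chi(\theta)=\max\{0,1-L^{6l}\dist(\theta,\Theta_N)\},\qquad
 \av f=\iint f(\theta,u)\chi(\theta)\,du\,d\theta.
\]
If $\chi(\theta)>0$, then $F_i(\theta,\cdot)\le2M$ for $i\le6l$. By
\eqref{count}, for such $\theta$ and every $u$,
\begin{equation}\label{few}
 \#\{w\in\A^i:\dist(u,\pi_\theta K_w)\le3L^{-i}\}\le2M\qquad(i\le6l).
\end{equation}
When an index $j\ge2l$ has been fixed, we write $\overline f=\phi_{j-2l}*f$.

\begin{lemma}\label{local}
Let $\psi,\eta$ be admissible and $2l\le j\le N$. Then
\[
 \overline{T_j\psi\;T_j\eta}=\Bigl(\int T_l\psi\;T_l\eta\Bigr)D_{j-2l}+e,
 \qquad\av{|e|}\lesssim N^{-20}.
\]
The integral in parentheses is $O(M)$ where $\chi>0$.
\end{lemma}

\begin{proof}
Let $k=j-l$ and $f_{w,w'}=T_j^w\psi\;T_j^{w'}\eta$ for $w,w'\in\A^k$. The signed
measure
\[
 f_{w,w'}\,du-\Bigl(\int f_{w,w'}\Bigr)L^k\pi_\theta\mu_w
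\]
has total mass zero and is supported in an interval of length $6L^{-k}$. So its
convolution with $\phi_{k-l}$ has $L^1$ norm $O(L^{-l}\|f_{w,w'}\|_1)$. Where
$\chi>0$, \eqref{ss} gives $|T_j^w\psi|\lesssim M$, and $F_k^w=1$ on the support
of $T_j^w\psi$. The same holds for $\eta$. Hence
$\sum|f_{w,w'}|\lesssim M^2F_k^2$, and by \eqref{pairs}
\[
 \overline{T_j\psi\;T_j\eta}
 =\sum_{w,w'}\Bigl(\int f_{w,w'}\Bigr)L^kD^w_{j-2l}+e_1,
 \qquad\av{|e_1|}\lesssim L^{-l}M^2N.
\]
We have $L^k\int f_{w,w}=\int T_l\psi\;T_l\eta$, so the diagonal gives the main
term. Each function $L^kD^w_{j-2l}$ has integral one. By Lemma \ref{decor} with
$B=N^4$ and \eqref{energy}, the other terms contribute
$O(N^2L^{-\gamma l/8}N)$ to $\av{|e|}$. The last claim follows from
$\int F_l^2\le16M$.
\end{proof}

A small change of $\theta$ slides the projections of two distant pieces past
each other and hardly changes either of them. This gives the following
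substitute for independence.

\begin{lemma}\label{slide}
Let $\psi$ be admissible and let $f_1,f_2$ be $1$-Lipschitz functions on $\R$
vanishing at $0$. Let $j\ge12l$ and $k\le6l$, and suppose that the longest
common prefix of $v,v'\in\A^k$ has length $i\le k-3l$. Then
\[
 \av{f_1(T_j^v\psi)\,f_2(T_j^{v'}\psi)}
 =\av{\overline{f_1(T_j^v\psi)}\;\,\overline{f_2(T_j^{v'}\psi)}}
 +O\bigl(L^{-l}I(v,v')\bigr).
\]
\end{lemma}

\begin{proof}
Put $U_r(\theta,u)=f_r(T_{j-k}\psi(\theta,L^ku))$ for $r=1,2$, write
$z=z_v-z_{v'}=(x,y)$, and define
\[
 Q(s)=\iint\chi(\theta)\,U_1(\theta,u)\,U_2(\theta,u+\pi_\theta z+s)\,du\,d\theta.
\]
The left side in the lemma is $Q(0)$. The first term on the right is the average
of $Q$ against $\phi_{j-2l}*\phi_{j-2l}$. So it suffices to estimate $Q(s)-Q(0)$
for $|s|\le2L^{2l-j}$.

All these numbers vanish unless $|\pi_\theta z|\le8L^{-k}$ for some
$\theta\in J$. Since $|z|\gtrsim L^{-i}\ge L^{3l-k}$, we may therefore assume
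that $|x|\gtrsim L^{-i}$. Put $\sigma=s/x$, so that $|\sigma|\lesssim L^{k-l-j}$.
Replacing $\theta$ by $\theta-\sigma$ gives
\[
 Q(s)=\iint\chi(\theta-\sigma)\,U_1(\theta-\sigma,u)\,
 U_2(\theta-\sigma,u+\pi_\theta z)\,du\,d\theta.
\]
We have $|\chi(\theta-\sigma)-\chi(\theta)|\le L^{6l}|\sigma|\lesssim L^{-l}$.
Also $|U_r(\theta,u)|\lesssim F_{j-k}(\theta,L^ku)$ and
\[
 |U_r(\theta-\sigma,u)-U_r(\theta,u)|
 \lesssim L^{j-k}|\sigma|F_{j-k}(\theta,L^ku)\lesssim L^{-l}F_{j-k}(\theta,L^ku).
\]
Thus $|Q(s)-Q(0)|\lesssim L^{-l}\int_J\int F_j^vF_j^{v'}\,du\,d\theta$, and
\eqref{pairs} completes the proof.
\end{proof}

The next lemma is a Lindeberg condition. Its proof imitates the fourth moment
estimate for a sum of independent variables with mean zero.

\begin{lemma}\label{lind}
For admissible $\psi$ and $0\le j\le N$,
\[
 \av{|T_j\psi|^2\min\{1,|T_j\psi|/N\}}\lesssim N^{-1/4}.
\]
\end{lemma}

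\begin{proof}
Fix a smooth function $\Phi\ge0$ with $\Phi(x)=0$ for $|x|\le1/2$ and
$\Phi(x)=x^2$ for $|x|\ge1$. Then
$|\Phi^{(i)}(x)|\lesssim|x|^{2-i}\min\{1,x^2\}$ for $i=0,1,2$. Put
$\rho(x)=\min\{x^2,|x|\}$. We claim that for real $x_1,\dots,x_r$,
\begin{equation}\label{taylor}
 \Bigl|\Phi\Bigl(\sum_ix_i\Bigr)-\sum_i\Phi(x_i)-\sum_{i\ne i'}\Phi'(x_i)x_{i'}\Bigr|
 \lesssim r^4\sum_{i\ne i'}\rho(x_i)\rho(x_{i'}).
\end{equation}
We may assume that $r\ge2$ and $|x_1|\ge|x_2|\ge\dots\ge|x_r|$. Then both
$x_2^2\min\{1,x_1^2\}$ and $|x_1x_2|\min\{1,x_2^2\}$ are at most
$\rho(x_1)\rho(x_2)$. Taylor's formula at $x_1$ gives
\[
 \Phi\Bigl(\sum_ix_i\Bigr)=\Phi(x_1)+\Phi'(x_1)\sum_{i\ge2}x_i
 +O\bigl(r^4x_2^2\min\{1,x_1^2\}\bigr).
\]
Each remaining term $\Phi(x_i)$ or $\Phi'(x_i)x_{i'}$, $i\ge2$, is
$O(|x_1x_2|\min\{1,x_2^2\})$. This proves \eqref{taylor}.

Let $h=N^{2/3}$ and $Y_j=\av{\Phi(T_j\psi/h)}$. If $j\le12l$, then
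$|T_j\psi|\lesssim M^2$ where $\chi>0$, by \eqref{ss} and \eqref{few}, so
$Y_j=0$. Let $12l<j\le N$ and write $x_w=T_j^w\psi/h$. By \eqref{ss},
$\sum_{a\in\A}\av{\Phi(x_a)}=Y_{j-1}$. We apply \eqref{taylor} to the non-zero
numbers $x_w$, $w\in\A^{3l}$, of which there are at most $2M$. We also apply it
separately to those with each given first letter, and subtract. The result is
$Y_j-Y_{j-1}=S_1+O(M^4S_2)$, where
\[
 S_1=\sum_{\substack{w,w'\in\A^{3l}\\ w_0\ne w'_0}}\av{\Phi'(x_w)x_{w'}},\qquad
 S_2=\sum_{w\ne w'\in\A^{3l}}\av{\rho(x_w)\rho(x_{w'})}.
\]

Since $\psi$ has integral zero,
$|\overline{x_{w'}}|\lesssim L^{-2l}F^{w'}_{j-2l}$. Moreover
$|\overline{\Phi'(x_w)}|\lesssim\overline{F_j^w}\lesssim F^w_{j-2l}$. Lemma
\ref{slide}, \eqref{pairs} and \eqref{energy} give $|S_1|\lesssim lL^{-l}$.

By \eqref{few} we have $\rho(x_w)\lesssim M^2\sum_v\rho(x_v)$, where $v$ runs
over the extensions of $w$ in $\A^{6l}$. Lemma \ref{slide} applies to extensions
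of two distinct words of $\A^{3l}$, so
\[
 S_2\lesssim M^4\Bigl(lL^{-l}
 +\sum_{v\ne v'\in\A^{6l}}\av{\overline{\rho(x_v)}\;\,\overline{\rho(x_{v'})}}\Bigr).
\]
Lemma \ref{local} with index $j-6l$, rescaled by \eqref{ss}, shows that
\[
 \overline{x_v^2}\le CMh^{-2}F^v_{j-2l}+e_v,\qquad e_v\ge0,\qquad
 \sum_v\av{e_v}\lesssim N^{-20},
\]
with $e_v$ supported within $3L^{-6l}$ of $\pi_\theta K_v$. By the
Cauchy--Schwarz inequality, $\overline{\rho(x_v)}\le\min\{t,\sqrt t\}$ with
$t=\overline{x_v^2}$. This function of $t$ is increasing and subadditive, so
\[
 \overline{\rho(x_v)}\le CMh^{-2}F^v_{j-2l}+\sqrt{e_v}.
\]
By \eqref{few}, the sum $E=\sum_v\sqrt{e_v}$ satisfies
$\av{E^2}\lesssim MN^{-20}$. Using \eqref{pairs}, \eqref{energy} and the
Cauchy--Schwarz inequality we get
\begin{align*}
 \sum_{v\ne v'}\av{\overline{\rho(x_v)}\;\,\overline{\rho(x_{v'})}}
 &\lesssim\frac{M^2}{h^4}\sum_{v\ne v'}I(v,v')+M\av{F_{j-2l}E}+\av{E^2}\\
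 &\lesssim lM^2h^{-4}.
\end{align*}

Altogether $Y_j-Y_{j-1}\lesssim lM^{10}h^{-4}$, and so
$Y_j\lesssim NlM^{10}h^{-4}$ for all $j\le N$. Separate the points where
$|T_j\psi|\le h$ from the others and use \eqref{TL2}. The quantity in the lemma
is then at most $Ch/N+h^2Y_j\lesssim lM^{10}N^{-1/3}\lesssim N^{-1/4}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Let $\theta\in\Theta_N$ and $0\le s\le\Lambda/N$. Note that
$0\le\kappa_l\lesssim M$, that $g_j'(s)=\int D_je^{-sD_j}\in[0,1]$, and that
$|g_j''|\le\int D_j^2$. We first show that for $0\le j<N$,
\begin{equation}\label{step}
 \bigl|g_{j+1}(s)-g_j(s)+\tfrac12\kappa_ls^2g_j'(s)\bigr|\le\Lambda s^2R_j(\theta),
\end{equation}
where $R_j$ does not depend on $s$ or $\Lambda$, $R_j\lesssim M$ for $j<2l$, and
$\int_{\Theta_N}R_j\,d\theta\lesssim lN^{-1/4}$ for $j\ge2l$.

By \eqref{ito}, $g_{j+1}(s)-g_j(s)=-s^2A$ with
\[
 A=\int_0^1\!\!\int e^{-sD_{j,t}}\,T_j\alpha\;T_j\beta^t\,du\,dt.
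\]
If $j<2l$, then $|A|\lesssim\int F_j^2\lesssim M$, which suffices. If $j\ge2l$,
we pass from $A$ to $\frac12\kappa_lg_j'(s)$ in three steps.

First we replace $e^{-sD_{j,t}}$ by $\overline W$, where $W=e^{-sD_{j-2l}}$. For
$|y|\le1$, the difference $D_{j,t}(u)-D_{j-2l}(u+yL^{2l-j})$ is the value at $u$
of
\[
 T_j(t\alpha')+\sum_{i=j-2l}^{j-1}T_i\alpha'+T_{j-2l}\bigl(\phi-\phi(\cdot+y)\bigr).
\]
Lemma \ref{lind} applies to each of these $2l+2$ terms. We use the inequality
$|e^{-sx}-e^{-sx'}|\le\Lambda\min\{1,|x-x'|/N\}$ for $x,x'\ge0$, the
subadditivity of $\min\{1,\cdot\}$, and
\[
 |x_1x_2|\min\{1,|x_3|/N\}\le\sum_{i=1}^3x_i^2\min\{1,|x_i|/N\}.
\]
After integration with respect to $du\,dt\,\phi(y)dy$, the error is at most
$\Lambda$ times a function of $\theta$ whose integral over $\Theta_N$ is
$O(lN^{-1/4})$.

Second, $\int_0^1\beta^t\,dt=\beta^{1/2}$ and $\phi$ is even. So by Lemma
\ref{local} and \eqref{kappa} the new expression equals
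\[
 \int W\;\overline{T_j\alpha\;T_j\beta^{1/2}}
 =\tfrac12\kappa_l\,g'_{j-2l}(s)+O\Bigl(\int|e|\Bigr).
\]

Third, apply \eqref{ito} to $G(x)=xe^{-sx}$, for which $|G''|\le2s$. This gives
\[
 |g_j'(s)-g'_{j-2l}(s)|\le\frac{2\Lambda}N\sum_{i=j-2l}^{j-1}
 \int_0^1\|T_i\alpha\|_2\|T_i\beta^t\|_2\,dt.
\]
By \eqref{TL2}, replacing $g'_{j-2l}$ by $g_j'$ adds $O(lM/N)$ to the integral
of $R_j$. This proves \eqref{step}.

Now fix $k\le N$ and put $s_j=s/(1+\kappa_l(k-j)s/2)$ for $0\le j\le k$. Then
$s_j\le s_k=s$ and
\[
 s_{j+1}-s_j=\tfrac12\kappa_ls_js_{j+1}=\tfrac12\kappa_ls_{j+1}^2+O(M^2s^3).
\]
Combining \eqref{step} at $s_{j+1}$ with Taylor's formula for $g_j$ at
$s_{j+1}$, we get
\[
 |g_{j+1}(s_{j+1})-g_j(s_j)|\lesssim\Lambda s^2R_j+M^2s^3+M^2s^4\int D_j^2.
\]
Sum over $j<k$ and use $g_0(s_0)=s_0+O(s^2)$. We obtain
$|g_k(s)-s_0|\le\Lambda^4\E_N/N$ with
\[
 \E_N=C\Bigl(\frac1N\sum_{j<N}R_j+\frac{M^2}N
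 +\frac{M^2}{N^3}\sum_{j<N}\int D_j^2\Bigr).
\]
By the bounds on $R_j$ and \eqref{pairs}, the integral of $\E_N$ over $\Theta_N$
is $O(N^{-1/5})$.
\end{proof}

\section{Applications}\label{appl}

We begin with the analogue of Yaglom's limit law for critical branching
processes.

\begin{theorem}\label{yaglom}
For almost every $\theta\in[-1,1]$ and every $t\ge0$,
\[
 \lim_{k\to\infty}\frac{|\{D_k>tk\}|}{|\{D_k>0\}|}=e^{-2t/\kappa(\theta)}.
\]
\end{theorem}

\begin{proof}
Under normalized Lebesgue measure on $\{D_k>0\}$, the Laplace transform of
$D_k/k$ at $s$ is $1-g_k(s/k)/p_k$. By \eqref{laplace} and \eqref{kolm} it
converges to $(1+\kappa s/2)^{-1}$. This is the Laplace transform of the
exponential law with mean $\kappa/2$.
\end{proof}

For the four-corner set, Bateman and Volberg \cite{BaV} asked for the median
over $V$ of the length of the projection of the $k$th generation, and showed
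that it is at least $c/k$. By Theorem \ref{main} it is comparable to $1/k$. They
also proved that the Favard length of the $k$th generation is at least
$c(\log k)/k$. So the convergence in Theorem \ref{main} does not always hold in
$L^1$, and we do not determine the order of the Favard length for the
four-corner set. We show next that for most digit sets the limit can be
integrated.

\begin{definition}\label{spread}
Let $\eps_0=10^{-7}$. A set $\A$ of $L\ge3$ points in the unit disc is
\emph{well spread} if
\begin{itemize}
\item[(1)] its points are $10/L$-separated,
\item[(2)] every strip of width $10/L$ contains at most $L^{\eps_0}$ of them,
\item[(3)] every disc of radius $10/L$ contains $a+b$ for at most $L^{1/4}$
 pairs $(a,b)\in\A^2$,
\item[(4)] for every unit vector $e$ and every $|t|\le1$, at least
 $L^{1-\eps_0}$ pairs $(a,b)\in\A^2$ with $a\ne b$ satisfy
 $|t+e\cdot(a-b)|\le1/L$.
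\end{itemize}
\end{definition}

\begin{theorem}\label{favard}
A well spread set is the digit set of a Cantor set $K$ for which
\[
 \lim_{\delta\to0}\ \log(1/\delta)\Fav(K(\delta))
 =2\log L\int_{G(2,1)}\frac{dV}{\tau(V)}\in(0,\infty).
\]
If $\A$ is chosen uniformly among the $10/L$-separated configurations of $L$
points in the unit disc, then it is well spread with probability tending to one
as $L\to\infty$.
\end{theorem}

\begin{proof}
\emph{Step 1: consequences of the definition.} Before normalization we have
$K\subset B(0,3/2)$. So the sets $K_a$ are disjoint by (1), and $\A$ is not
collinear by (2). Choosing the letters of $w\in\A^i$ one at a time, we see from
(2) that at most $L^{\eps_0i}$ sets $K_w$ come within $L^{-i}$ of a given line.
In the same way (3) gives $\mu*\mu(B(z,L^{-i}))\le L^{-7i/4}$. Hence $\mu*\mu$
has finite $\frac32$-energy, and by \eqref{Hint} we may take $\gamma=1/2$.

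For $w,w'\in\A^i$ let $t=L^ie\cdot(z_w-z_{w'})$. Appending letters $a,b$ changes
$t$ into $L(t+e\cdot(a-b))$. By (4), at least $L^{(1-\eps_0)i}$ pairs with
$w_0\ne w_0'$ have $|t|\le1$. We insert these pairs, with $i=j+O(1)$, in the
first formula of \eqref{kappa}. In the normalization of Section \ref{preli} we
have thus shown that, uniformly in $\theta$,
\[
 F_j\lesssim L^{\eps_0j},\qquad\kappa_j\gtrsim L^{-\eps_0j}.
\]
Since $L^{6\eps_0l}\lesssim N^{2880\eps_0}=o(M)$, for large $N$ we have
$\kappa_l\ge1/M$ and $\Theta_N=\{\theta\in[-1,1]:H(\theta)\le N^4\}$.

Let $\Omega_N$ be the set of $\theta\in\Theta_N$ for which
$\sum_{j\ge l}|\kappa_{j+1}-\kappa_j|\le1/N$, and for which the errors in Lemma
\ref{local} with $\psi=\eta\in\{\alpha,\beta^0,\beta^1\}$ and $2l\le j\le N$ all
satisfy $\int|e|\le1/N$. By Lemma \ref{sob}, \eqref{kconv}, Lemma \ref{local}
and Markov's inequality,
\[
 |[-1,1]\setminus\Omega_N|\lesssim N^{-4}.
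\]
On $\Omega_N$ we have $\kappa\ge1/(2M)$. Hence $1/\kappa$ is integrable on
$[-1,1]$.

\emph{Step 2: a rough bound outside a very small set.} Let $\theta\in\Omega_N$.
Then $1/(2M)\le\kappa_j\lesssim M$ for $j\ge l$, so
\begin{equation}\label{second}
 \int D_N^2\ge\frac N{4M},\qquad
 \int F_j^2\lesssim\int D_j^2\lesssim MN\quad(j\le N).
\end{equation}
Let $R=M^5N$, and define $G$ by $G(0)=G'(0)=0$ and $G''(x)=\min\{1,x/R\}$. Let
$2l\le j<N$. By \eqref{ss} and \eqref{count},
$D_{j,t}(u)\lesssim MF_{j-2l}(u')$ whenever $|u-u'|\le L^{2l-j}$. Therefore
$G''(D_{j,t})\lesssim\overline W$ with $W=\min\{1,MF_{j-2l}/R\}$. Now
\eqref{ito}, Lemma \ref{local} and \eqref{second} give
\begin{align*}
 \int G(D_{j+1})-\int G(D_j)
 &\lesssim\sum_{\psi\in\{\alpha,\beta^0,\beta^1\}}\int W\,\overline{(T_j\psi)^2}\\
 &\lesssim\frac{M^2}R\int F_{j-2l}^2+\frac1N\lesssim M^{-2}.
\end{align*}
Since $\int G(D_{2l})\lesssim M$ and $G(x)\ge x^2/6$ for $x\ge R$, the integral
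of $D_N^2$ over $\{D_N>R\}$ is $O(N/M^2)$. Its integral over
$\{D_N\le N/(16M)\}$ is at most $N/(16M)$. By \eqref{second}, for large $N$,
\[
 \int_{\{D_N>N/(16M)\}}D_N\ge\frac{N}{8MR}=\frac1{8M^6}.
\]
Lemma \ref{rec} with $k=N-2$ and $h=N/(16C_1M)$ yields
\[
 p_{N-2+k'}\le\frac{16C_1M}{N}+\Bigl(1-\frac1{8M^6}\Bigr)p_{k'}\qquad(k'\ge2).
\]
Iterating $\lfloor M^7\rfloor$ times, we get $p_k\lesssim M^7/N$ for
$k\ge M^7N$. Given a large $k$, take $N=\lfloor k^{1000/1007}\rfloor$. It
follows that
\begin{equation}\label{rough}
 p_k\le k^{-49/50}\quad\text{outside a set of $\theta$ of measure }O(k^{-3}).
\end{equation}

\emph{Step 3: uniform integrability.} Now let $N=k+2$ and $h=k^{49/50}$. Suppose
that $\theta\in\Omega_N$, $\E_N(\theta)\le N^{-1/10}$ and $p_k\le1/h$. This
excludes a set $B_k$ of measure $O(k^{-1/10})$. We have $\kappa_l\ge\kappa/2$,
so Proposition \ref{key} with $\Lambda=N/h$ shows that $g_k(1/h)$ and
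$g_{k+2}(1/h)$ are $O((1+1/\kappa)/k)$. By Lemma \ref{rec},
\[
 kp_{2k}\lesssim k\,g_k(1/h)+k\,p_k\,h\,g_{k+2}(1/h)\lesssim1+1/\kappa.
\]
On the excluded set, \eqref{rough} and the trivial bound $p_k\lesssim1$ give
\[
 \int_{B_k}kp_{2k}\,d\theta\lesssim k^{1/50-1/10}+k^{-2}\to0.
\]
As $p_k$ decreases in $k$, the functions $kp_k$ are uniformly integrable, and
\eqref{kolm} holds in $L^1([-1,1])$. Definition \ref{spread} is invariant under
interchanging the coordinates, so the first assertion follows.

\emph{Step 4: most digit sets are well spread.} In this step constants are
absolute. Take $L$ independent uniform points in the disc. For large $L$,
condition (1) has probability at least $\prod_{i<L}(1-100i/L^2)\ge c>0$. So it
suffices to show that, with probability tending to one, either (1) fails or
(2)--(4) hold. Put $r=\lceil\log L\rceil$. Then $C^r/r!$ decays faster than
every power of $L$.

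The part of any strip of width $10/L$ in the disc lies in one of $O(L^2)$ fixed
strips of width $20/L$. Each of these contains $r$ points with probability at
most $C^r/r!$. This gives (2), with $r$ in place of $L^{\eps_0}$.

For (3) it suffices to consider $O(L^2)$ fixed discs of radius $20/L$. Under
(1), each point belongs to $O(1)$ pairs with sum in a given disc, and $O(1)$
such pairs have $a=b$. So a failure of (3) produces $r$ disjoint pairs of
distinct points with sums in one disc. For each disc this has probability at
most $L^{2r}(C/L^2)^r/r!=C^r/r!$.

For (4) it suffices to consider $O(L^2)$ pairs $(e,t)$, with $1/(2L)$ in place
of $1/L$, and by symmetry we may take $t\ge0$. Outside probability $e^{-cL}$, at
least $cL$ points $a$ in the first half of the sample have
$-3/4\le e\cdot a\le-1/4$. Each strip $\{b:|t+e\cdot(a-b)|\le1/(2L)\}$ with such
an $a$ meets the disc in area at least $c/L$. If the first half satisfies the
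bound just proved for (2), these strips overlap at most $r$ times, so their
union has area at least $c/r$ in the disc. By Chernoff's inequality it contains
at least $cL/r\ge L^{1-\eps_0}$ points of the second half, outside conditional
probability $e^{-cL/r}$.
\end{proof}

Cantor sets with digits $\A\subset\R^d$, $d\ge2$, are defined exactly as in the
plane.

\begin{corollary}\label{highdim}
Let $K\subset\R^d$ be a Cantor set with digits $\A$. For almost every line
$V\in G(d,1)$, the quantity $\log(1/\delta)\,\hm^1(P_V(K(\delta)))$ has a
positive and finite limit as $\delta\to0$.
\end{corollary}

\begin{proof}
Since $\A-\A$ has at most $L^2-L+1$ points, $K-K$ has upper box dimension less
than $2$. The planes $W\in G(d,2)$ with $|P_Wz|\le r$ have measure
$O(r^2/|z|^2)$. Hence, for almost every $W$, the map $P_W$ is injective on $K$
and $P_W(\A)$ is not collinear. Then $P_W(K)$ is a Cantor set with $L$ digits.
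For a line $V\subset W$ we have $P_V=P_V\circ P_W$, so the claim follows from
Theorem \ref{main} and Fubini's theorem.
\end{proof}

Finally we turn to the Heisenberg group $\He^n=\R^{2n}\times\R$, with the
product $*$, the dilations $\delta_s$ and the Heisenberg metric used in
\cite{H}. Let $\Pi(z,t)=z$. Every line $V\subset\R^{2n}$ is isotropic, and the
horizontal projection onto $\mathbb V=V\times\{0\}$ is
$P_{\mathbb V}=P_V\circ\Pi$. The following gives the rate in the case $m=1$ of
\cite[Corollary 4.4]{H} for self-similar sets lying over Cantor sets.

\begin{corollary}\label{heis}
Let $q_1,\dots,q_L\in\He^n$, and suppose that the points $\Pi(q_i)$ are the $L$
digits of a Cantor set in $\R^{2n}$. Let $E\subset\He^n$ be the non-empty
compact set with $E=\bigcup_iq_i*\delta_{1/L}(E)$, and let $E(r)$ be its
$r$-neighbourhood in the Heisenberg metric. Then for almost every
$V\in G(2n,1)$, the quantity $\log(1/r)\,\hm^1(P_{\mathbb V}(E(r)))$ has a
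positive and finite limit as $r\to0$.
\end{corollary}

\begin{proof}
The map $\Pi$ is a homomorphism which commutes with dilations and sends
Heisenberg balls onto Euclidean balls of the same radius. So $K=\Pi(E)$ is the
Cantor set with digits $\Pi(q_i)$, and $\Pi(E(r))=K(r)$. Apply Corollary
\ref{highdim}.
\end{proof}

\end{document}
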